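\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[left=30mm,right=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mb}{\partial_*}
\newcommand{\ov}{\overline}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\gate}{gate}
\DeclareMathOperator{\st}{St}

\title{Finitely presented groups without sigma-compact Morse boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finitely presented groups whose Morse boundary is not $\sigma$-compact. These groups are not Morse local-to-global, which answers a question of Russell, Spriano and Tran. One example has polynomial Dehn function, and another is the fundamental group of a closed aspherical $4$-manifold. The examples come from a Morse version of Higman's embedding theorem: a finitely generated group is a Morse subgroup of a finitely presented group if and only if it is recursively presented.
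\end{abstract}

\maketitle

\section{Introduction}

The Morse boundary $\mb G$ of a finitely generated group $G$ \cite{CS15,Cor17} records the geodesic rays of $G$ that behave like rays in a hyperbolic space. Zbinden \cite{Zbi26} discovered that it need not be $\sigma$-compact, and determined for which $C'(1/6)$--groups it is. This topological property has since been given a geometric meaning. He, Spriano and Zbinden \cite{HSZ24} proved that groups with the Morse local-to-global property of \cite{RST22} have $\sigma$-compact Morse boundary, and Abbott and Zbinden \cite{AZ26} proved the converse for all finitely generated groups.

To our knowledge, all groups known to fail these two equivalent properties are infinitely presented. The method of \cite{Zbi26} cannot avoid this, since a finite $C'(1/6)$--presentation defines a hyperbolic group. Russell, Spriano and Tran \cite[Question 1]{RST22} asked whether some finitely presented group is not Morse local-to-global. We show that the answer is yes, even under further restrictions on the group.

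\begin{thmintro}\label{thm:examples}
Each of the following classes contains a finitely presented group whose Morse boundary is not $\sigma$-compact, and which is therefore not Morse local-to-global.
\begin{enumerate}
\item Groups with a finite aspherical presentation.
\item Groups with polynomial Dehn function.
\item Fundamental groups of closed aspherical $4$-manifolds.
\end{enumerate}
\end{thmintro}

The dimension in (3) is the smallest possible, because closed $3$-manifold groups are Morse local-to-global \cite{RST22}.

Having $\sigma$-compact Morse boundary passes to Morse (also called strongly quasiconvex) subgroups. We deduce Theorem \ref{thm:examples} from an example in \cite{Zbi26} and the following complete description of the Morse subgroups of finitely presented groups.

\begin{thmintro}\label{thm:embedding}
A finitely generated group $H$ embeds as a Morse subgroup in a finitely presented group $G$ if and only if $H$ is recursively presented. In that case the embedding can be chosen malnormal. In addition, any one of the following can be arranged.
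\begin{enumerate}
\item If $H$ has a recursive aspherical presentation, then $G$ has a finite aspherical presentation.
\item If $H$ has solvable word problem, then so does $G$.
\item If the word problem of $H$ is in $\mathrm{NP}$, then $G$ has polynomial Dehn function.
\end{enumerate}
\end{thmintro}

In particular, a Morse subgroup of a finitely presented group need not be finitely presented. There is also a universal form.

\begin{corintro}\label{cor:universal}
There is a finitely presented group that contains every finitely generated recursively presented group as a Morse subgroup.
\end{corintro}

By \cite{Tra19}, the Morse boundary of this one group contains a homeomorphic copy of the Morse boundary of every such group.

Theorem \ref{thm:embedding} belongs to a line of refinements of Higman's theorem \cite{Hig61}. Ol'shanskii \cite{Ols97} made the embedding undistorted. Birget, Ol'shanskii, Rips and Sapir \cite{BORS02} controlled the Dehn function as well, and Wagner \cite{Wag24} made the embedding undistorted and malnormal. Sapir \cite{Sap14} preserved asphericity, and suggested without proof that his embedding is undistorted and malnormal (Remark 5.23 of the arXiv version). Morse subgroups are undistorted, so Theorem \ref{thm:embedding} shows that an aspherical embedding with both properties exists.

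We use the theorems of \cite{Hig61}, \cite{Sap14} and \cite{BORS02} as black boxes, and we apply them to auxiliary groups. We fill each relator of $H$ with a Euclidean grid, and colour the edges of all grids with finitely many colours. Using the device of Higman, Neumann and Neumann \cite{HNN49}, we encode the infinitely many edges of each colour in a finitely generated free group. Every relation then lies in one of finitely many finitely generated subgroups, and each of these sees only a bounded part of the Cayley complex of $H$. We attach a finitely presented group along each of them. However badly the attached groups distort the metric, they cannot help a path to travel along $H$.

We do not settle whether groups with quadratic Dehn function are Morse local-to-global, which is asked in \cite{RST22} and \cite{AZ26}. We do show that ``polynomial'' cannot be replaced by ``quadratic'' in Theorem \ref{thm:embedding} (Proposition \ref{prop:quadratic}).

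\subsection*{Outline}
Section \ref{sec:prelim} collects background on Morse subgroups, amalgams and embedding theorems. In Section \ref{sec:criterion} we introduce shadow maps, which certify that a subgroup is Morse and which extend over amalgams. In Section \ref{sec:construction} we construct $G$ and prove the first part of Theorem \ref{thm:embedding}. Statements (1)--(3) of that theorem are proved in Section \ref{sec:refinements}. Section \ref{sec:examples} contains the proofs of Theorem \ref{thm:examples} and Corollary \ref{cor:universal}.

\section{Preliminaries}\label{sec:prelim}

\textbf{Notation and Conventions:} A finitely generated group carries a word metric $d$. The length of a word or edge path $p$ is $\abs p$. A group is \emph{recursively presented} if it has a presentation with finitely many generators and a recursively enumerable set of relators. A \emph{recursive aspherical presentation} has finitely many generators, a recursive set of cyclically reduced relators, and an aspherical presentation complex.

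\subsection{Morse subgroups and the Morse boundary}

Let $G$ be finitely generated. A subset $A$ of its Cayley graph is \emph{$M$-Morse}, for a function $M$ called a gauge, if every $(Q,Q)$-quasi-geodesic with endpoints in $A$ stays within distance $M(Q)$ of $A$. To prove that a subgroup is Morse, it is enough to consider edge paths $p$ such that
\begin{equation}\label{eq:qg}
\abs q\leq Q\,d(x,y)+Q\quad\text{for every subpath $q$ of $p$, with endpoints $x,y$.}
\end{equation}
Morse subgroups are finitely generated and undistorted \cite[Theorem 1.2]{Tra19}. We need only one fact about the topology of $\mb G$. It is $\sigma$-compact if and only if there is a countable set of gauges such that every Morse geodesic ray is Morse with one of these gauges \cite[Lemma 2.7]{HSZ24}.

\begin{lem}\label{lem:transitive}
Let $H$ be a Morse subgroup of $G$.
\begin{enumerate}[label=(\roman*)]
\item Every Morse subset of $H$ is Morse in $G$.
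\item If $\mb G$ is $\sigma$-compact, then so is $\mb H$.
\end{enumerate}
\end{lem}

\begin{proof}
A quasi-geodesic of $G$ with endpoints in $H$ stays close to $H$. Since $H$ is undistorted, it is close to a quasi-geodesic of $H$ with the same endpoints. All constants depend only on the original ones, which gives (i).

For (ii), let $(M_n)_n$ be a countable set of gauges for $G$ as above. A Morse geodesic ray $\gamma$ of $H$ is a Morse quasi-geodesic of $G$ by (i). Hence, for some integers $k$ and $n$, it is at Hausdorff distance at most $k$ from an $M_n$-Morse geodesic ray of $G$. So $\gamma$ is Morse in $G$, and therefore in $H$, with a gauge depending only on $(k,n)$.
\end{proof}

\subsection{Stars of groups}

Let $V$ be a group. For $i$ in a finite set $I$, let $A_i$ be a common subgroup of $V$ and of a group $V_i$. The \emph{star} $\hat V$ with \emph{centre} $V$ is obtained by amalgamating each $V_i$ to $V$ along $A_i$. Its Bass--Serre tree has vertices $xV$ and $xV_i$, and edges $xA_i$; see \cite{SW79}.

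If $x\in\hat V\setminus V$, the geodesic from the vertex $V$ to the vertex $xV$ starts with an edge $kA_i$, where $k\in V$. The elements $x$ with the same first edge form a \emph{branch}, and for these we put $\gate(x)=kA_i\subseteq V$. For $x\in V$ we put $\gate(x)=\{x\}$. Two facts can be read off from the tree.
\begin{enumerate}[label=(G\arabic*)]
\item If $x\notin V$ and $g$ lies in $V$ or in some $V_i$, then $xg$ lies in the branch of $x$ or in $\gate(x)$.
\item If $x\in V$ and $g\in V_i$, then $\gate(xg)\subseteq xA_i$.
\end{enumerate}

\begin{lem}\label{lem:substar}
Let $J\subseteq I$, let $M\leq V$ contain $A_j$ for all $j\in J$, and let $D=\langle M,V_j: j\in J\rangle$. Then $D$ is the star with centre $M$ and groups $V_j$, $j\in J$, and $D\cap V=M$. For every coset $xD$, the union of the gates of its elements lies in one coset $kM$ or in one coset $kA_i$, with $k\in V$ and $i\in I$.
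\end{lem}

\begin{proof}
Reduced words of the smaller star are reduced in $\hat V$, which gives the first two claims. Any two elements of $xD$ are connected by successive right multiplications by elements of $M$ and of the groups $V_j$. If $xD$ misses $V$, it lies in one branch by (G1). If it contains $k\in V$, then (G1), (G2) and induction on the number of multiplications show that all gates lie in $kM$.
\end{proof}

\begin{lem}\label{lem:cutting}
Let $w$ be a word of length $n$ whose letters lie in $V$ and the $V_i$, and which is trivial in $\hat V$. In at most $n$ steps, $w$ can be turned into a trivial word of $V$. Each step replaces a non-empty subword, whose letters lie in a single vertex group, by one equal letter from some $A_i$. Every new letter is represented by a subword of the original word.
\end{lem}

\begin{proof}
Assign each letter to a vertex group, and call a maximal subword assigned to one of the $V_i$ a block. While there is a block, the normal form theorem provides either a $V_i$-block representing an element of $A_i$, or a $V$-subword between two $V_i$-blocks representing an element of $A_i$. Replace it by one letter, assigned to $V$ in the first case and to $V_i$ in the second. The number of blocks drops.
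\end{proof}

\subsection{Embedding theorems}

We use the following three results.

\begin{thm}\label{thm:blackbox}
Let $D$ be a finitely generated group.
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite{Hig61}} $D$ embeds in a finitely presented group if and only if it is recursively presented.
\item \textup{\cite[Theorem 1.1]{Sap14}} If $D$ has a recursive aspherical presentation, then it embeds in a group with a finite aspherical presentation.
\item \textup{\cite[Theorem 1.1]{BORS02}} Suppose that the word problem of $D$ is accepted by a non-deterministic Turing machine in time at most $\tau(n)$, where $\tau^4$ is superadditive. Then $D$ is an undistorted subgroup of a finitely presented group with an isoperimetric function equivalent to $n^2\tau(n^2)^4$.
\end{enumerate}
\end{thm}

\section{Criterion for Morse subgroups}\label{sec:criterion}

In this section $H$ is a finitely generated group acting by isometries on a metric space $Y$, and we assume that the orbit maps are quasi-isometric embeddings. The action need not be cobounded. The criterion below is a variant of the principle that contracting subsets are Morse \cite{ACGH17}, with the projection taking values in $Y$ instead of $H$. Its hypotheses do not involve a metric on the ambient group.

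\begin{defn}[Shadow map]
Let $V$ be a group containing $H$. A \emph{shadow map} assigns to each $x\in V$ a non-empty set $\Sigma(x)\subseteq Y$ such that:
\begin{enumerate}[label=(S\arabic*)]
\item $\Sigma(hx)=h\Sigma(x)$ for all $h\in H$;
\item the sets $\Sigma(x)$ have uniformly bounded diameter;
\item for each $g\in V$, the set of $x$ with $\Sigma(x)\cap\Sigma(xg)=\emptyset$ is a finite union of cosets $Hx$.
\end{enumerate}
For $A\subseteq V$ we write $\Sigma(A)=\bigcup_{x\in A}\Sigma(x)$.
\end{defn}

\begin{prop}\label{prop:criterion}
If a finitely generated group $G\geq H$ has a shadow map, then $H$ is undistorted and Morse in $G$.
\end{prop}

\begin{proof}
Let $C$ bound the diameters of the shadows. Choose $\sigma(x)\in\Sigma(x)$ equivariantly, which is possible since $H$ acts freely on $G$. If the shadows of $x$ and $y$ meet, then $d_Y(\sigma(x),\sigma(y))\leq 2C$. For a generator $g$, the function $x\mapsto d_Y(\sigma(x),\sigma(xg))$ is constant on cosets $Hx$, so it is bounded by (S3). Thus $\sigma$ is Lipschitz. Its restriction to $H$ is an orbit map, so $H$ is undistorted. Fix $\lambda\geq1$ such that $\sigma$ is $\lambda$-Lipschitz and
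\[
d(h,h')\leq\lambda\, d_Y(\sigma(h),\sigma(h'))+\lambda\qquad\text{for all }h,h'\in H.
\]

Let $p$ be a path satisfying \eqref{eq:qg} with endpoints in $H$, and fix an integer $L>4\lambda CQ$. Apply (S3) to the finitely many $g$ of length at most $L$. We obtain an integer $R\geq 1$ such that the shadows of $x$ and $y$ meet whenever $d(x,y)\leq L$ and $d(x,H)\geq R$.

A vertex of $p$ at distance more than $R$ from $H$ lies on a subpath $q$ that stays at distance at least $R$ from $H$ and whose endpoints $x,y$ are at distance exactly $R$. Cutting $q$ into pieces of length at most $L$ gives $d_Y(\sigma(x),\sigma(y))\leq 2C(\abs q/L+1)$. Passing through points of $H$ nearest to $x$ and $y$, we get
\[
d(x,y)\leq 2R+\lambda\bigl(2\lambda R+2C(\abs q/L+1)\bigr)+\lambda .
\]
By \eqref{eq:qg} and the choice of $L$, it follows that $\abs q\leq\abs q/2+C'$, where $C'$ does not depend on $p$. So $p$ stays within distance $R+2C'$ of $H$.
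\end{proof}

\begin{lem}\label{lem:extension}
Let $\hat V$ be a star whose centre $V\geq H$ has a shadow map $\Sigma$. Suppose that the sets $\Sigma(kA_i)$, for $k\in V$ and $i\in I$, have uniformly bounded diameter. Then $x\mapsto\Sigma(\gate(x))$ is a shadow map on $\hat V$ extending $\Sigma$.
\end{lem}

\begin{proof}
Denote the extension by $\Sigma$ too. Properties (S1) and (S2) are clear. For (S3), fix $g=g_1\cdots g_n$ with each $g_j$ in a vertex group. Suppose that $\Sigma(x)\cap\Sigma(xg)=\emptyset$, and put $x_j=xg_1\cdots g_j$ for $0\leq j\leq n$. The $x_j$ do not all lie in one branch, so by (G1) some of them lie in $V$. Let $x_j$ and $x_k$ be the first and the last of these.

By (G1), $x_j\in\gate(x)$ and $x_k\in\gate(xg)$. Hence $\Sigma(x_j)\cap\Sigma(x_k)=\emptyset$. There are finitely many possibilities for $j$ and for $x_j^{-1}x_k=g_{j+1}\cdots g_k\in V$. So (S3) for $V$ leaves finitely many possibilities for $Hx_j$, and hence for $Hx$.
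\end{proof}

\section{Morse embeddings into finitely presented groups}\label{sec:construction}

Let $H=\langle\mc S\mid\mc R\rangle$, where $\mc S$ is finite and $\mc R$ is a recursively enumerable set of non-empty cyclically reduced words. In this section we construct groups
\[
H\leq K_0\leq K\leq G .
\]
The group $K_0$ has infinitely many generators in general, and relators of length four. The group $K$ is a finitely generated star with centre $K_0$, and $G$ is a finitely presented star with centre $K$. We then carry a shadow map from $K_0$ to $G$.

\subsection{Construction}

\textbf{The square complex.} Let $Z_0$ be the rose with petals indexed by $\mc S$, each subdivided into $8$ edges, and let $o$ be its centre. For $r\in\mc R$, let $Q_r$ be the grid $[0,2\abs r]^2$, tiled by unit squares. Its boundary has $8\abs r$ edges, and we glue it to $Z_0$ along the loop reading $r$. The resulting square complex $Z$ is a subdivision of the presentation complex of $H$. Vertices and edges outside $Z_0$ are called \emph{inner}. Let $Y$ be the universal cover of $Z$, let $Y_0$ be the preimage of $Z_0$, and measure distances in the $1$-skeleton.

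\begin{lem}\label{lem:orbit}
The orbit maps $H\to Y$ are quasi-isometric embeddings.
\end{lem}

\begin{proof}
Two boundary vertices of a square grid at distance $k$ are joined by a boundary path of length at most $2k$. So every path in $Y$ with endpoints in $Y_0$ can be replaced by a path in $Y_0$ at most twice as long. Finally, $Y_0$ is a subdivided Cayley graph of $H$.
\end{proof}

\textbf{Colouring the edges.} Each edge of $Z_0$ gets a colour of its own. The colour of an inner edge $e$ of $Q_r$ consists of the following data:
\begin{enumerate}[label=(\alph*)]
\item the class of $e$, as an edge of the plane, modulo translations by $2\Z^2$;
\item for each of the two ends of $e$, either the information that it is inner or the vertex of $Z_0$ to which it is glued.
\end{enumerate}
There are finitely many colours. The four edges of a square have distinct colours. This follows from (a) for inner edges, and from $r$ being cyclically reduced for the two boundary edges at a corner.

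We call the set of colours of a square a \emph{palette}. A set $T$ of colours is \emph{admissible} if it is a palette or a single colour. Let $Z_T$ be the subcomplex consisting of the edges with colour in $T$ and the squares bounded by such edges. Each square lies in $Z_T$ for exactly one palette $T$.

\begin{lem}\label{lem:colours}
If $T$ is admissible, then every component of $Z_T$ is contractible. Two vertices $u,v$ of a component are joined in $Z_T$ by a path of length at most $6$, whose inner edges lie in grids containing $u$ or $v$ as an inner vertex.
\end{lem}

\begin{proof}
\textbf{Case 1:} $T$ is a single colour. By (a), inner edges of this colour are disjoint within each grid. Each has at most one end on $Z_0$, and by (b) this end is the same for all of them. So $Z_T$ is a disjoint union of edges, or a set of edges joining one vertex of $Z_0$ to distinct inner vertices.

\textbf{Case 2:} $T$ is the palette of a square $q$. Let $\alpha$ be the part of $q$ on the boundary of its grid. It is empty, one edge, or two consecutive edges, and it embeds in $Z_0$. Let $\beta$ be the union of the remaining edges of $q$. The only edges of $Z_0$ in $Z_T$ are those of $\alpha$.

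By (a), an inner edge with colour in $T$, in any grid, lies in a translate $q'$ of $q$ by a vector in $2\Z^2$, and it belongs to the corresponding translate $\beta'$ of $\beta$. Distinct translates are disjoint in the grid. By (b), the edges of $\beta'$ with colour in $T$ meet $Z_0$ only at the ends of $\beta'$, and only if $\alpha\neq\emptyset$. There they are glued to the corresponding ends of $\alpha$.

Suppose that all edges of $\beta'$ have colour in $T$. If $\alpha$ is empty, then $q'$ is a component of $Z_T$. Otherwise, both ends of $\beta'$ are on the boundary of the grid and its other vertices are inner, so the rest of $\partial q'$ lies on the boundary of the grid. It maps to a reduced path of length at most $2$ joining the ends of $\alpha$. Since $Z_0$ has girth $8$, this path is $\alpha$. Thus $q'$ is a square of $Z_T$ attached along $\alpha$.

If some edge of $\beta'$ has colour outside $T$, then the edges of $\beta'$ in $Z_T$ form arcs. Each arc either misses $Z_0$, or has length at most $2$ and meets $Z_0$ in one end.

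Every square of $Z_T$ has two adjacent inner edges, so it is one of the squares $q'$ found above. Hence a component of $Z_T$ is an arc or a square in the interior of one grid, or it is $\alpha$ together with squares attached along $\alpha$ and arcs attached by one end. Both claims follow.
\end{proof}

\textbf{The group $K_0$.} Orient the edges of $Z$. Let $E$ be the set of edges, and $E_c$ the set of edges of colour $c$. Let $\ov Z$ be obtained from $Z$ by identifying all vertices, and put
\[
K_0=\pi_1(\ov Z)=\langle E\mid\text{boundaries of the squares}\rangle .
\]
For admissible $T$, let $\ov Z_T$ be the image of $Z_T$ in $\ov Z$, and let $M_T\leq K_0$ be generated by the edges with colour in $T$. We write $M_c$ for $M_{\{c\}}$.

The complex $\ov Z$ is homotopy equivalent to $Z$ with a cone attached over its vertex set, and this is a graph of spaces with trivial edge groups. So the universal cover $X$ of $\ov Z$ is a tree of copies of $Y$ glued at vertices. Identify the vertex set of $X$ with $K_0$, and $Y$ with the copy in which $1$ is a lift of $o$. Then $H=\pi_1(Z,o)$ is embedded in $K_0$ as the stabiliser of $Y$. There is an $H$-equivariant retraction $\pi\colon X\to Y$ that collapses every other copy to a vertex.

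\textbf{Encoding the edges.} Let $F$ be free on $a,b,t$. An inner vertex of $Z$ is a triple $(r,i,j)$. Using a standard binary encoding, assign distinct positive words $u_v$ in $a,b$ to the vertices $v$ of $Z$. We may assume that encoding and decoding take polynomial time, and that
\[
\abs r\leq\abs{u_v}\leq C_0\abs r\qquad\text{for every inner vertex $v$ of $Q_r$,}
\]
with a constant $C_0$. Put $g_v=u_vtu_v^{-1}$. Sending an edge from $v$ to $v'$ to $g_v^{-1}g_{v'}$ defines a homomorphism $\psi\colon K_0\to F$.

\begin{lem}\label{lem:psi}
Let $T$ be admissible. The composition $\pi_1(\ov Z_T)\to K_0\to F$ is injective. An element $m\in M_T$ with $\abs{\psi(m)}\leq n$ is a product of at most $3n$ edges of $Z_T$ and their inverses, each lying in $Z_0$ or in a grid $Q_r$ with $\abs r\leq n$.
\end{lem}

\begin{proof}
Let $v,v'$ lie in one component of $Z_T$. By Lemma \ref{lem:colours}, all paths in $Z_T$ from $v$ to $v'$ give the same element $[v,v']$ of $\pi_1(\ov Z_T)$. These elements generate the group. Write a non-trivial $m$ as a shortest product $[v_1,v_1']\cdots[v_k,v_k']$. Then $v_i\neq v_i'$ and $v_i'\neq v_{i+1}$ for all $i$. So no letter $t$ cancels in
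\[
\psi(m)=g_{v_1}^{-1}g_{v_1'}\cdots g_{v_k}^{-1}g_{v_k'} .
\]
Hence $\psi(m)\neq1$ and $2k\leq\abs{\psi(m)}$. Each $u_{v_i}$ and $u_{v_i'}$ is obtained from a prefix of the reduced word $\psi(m)$ by deleting the letters $t^{\pm1}$ and reducing. So it has length at most $\abs{\psi(m)}$. Now represent each $[v_i,v_i']$ by the path from Lemma \ref{lem:colours}.
\end{proof}

In particular, $M_T=\pi_1(\ov Z_T)$, and $M_c$ is free on $E_c$.

\textbf{The group $K$.} For each colour $c$ let $F_c$ be a copy of $F$, with basis $a_c,b_c,t_c$. Embed $M_c$ in $F_c$ by $\psi$. Let $K$ be the star with centre $K_0$ and groups $F_c$ attached along $M_c$. Eliminating the generators in $E$ gives
\begin{equation}\label{eq:K}
K=\langle a_c,b_c,t_c\ (c\text{ a colour})\mid\text{square relators}\rangle .
\end{equation}
Here a \emph{square relator} is the boundary word of a square, with each $e\in E_c$ replaced by the copy of $\psi(e)$ in $F_c$. Thus $K$ is recursively presented. The map $\psi$ extends to a homomorphism $K\to F$ that is the identity on each copy $F_c$.

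For a palette $T$, put $D_T=\langle F_c:c\in T\rangle\leq K$. This group is finitely generated and contains $M_T$. By Lemma \ref{lem:substar}, it is the star with centre $M_T$ and groups $F_c$, $c\in T$.

\textbf{The group $G$.} For each palette $T$, choose a finitely presented group $P_T\geq D_T$. This is possible by Theorem \ref{thm:blackbox}(i). Let $G$ be the star with centre $K$ and groups $P_T$ attached along $D_T$.

\begin{lem}\label{lem:fp}
The group $G$ is finitely presented.
\end{lem}

\begin{proof}
Take \eqref{eq:K}, finite presentations of the groups $P_T$, and finitely many relations expressing the generators of each $D_T$ in $P_T$. This presents $G$. A square relator with palette $T$ is a word in the generators of $D_T$ that is trivial in $D_T$, and hence in $P_T$. So all square relators follow from the other relations.
\end{proof}

\subsection{The subgroup $H$ is Morse}

\begin{prop}\label{prop:morse}
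For every choice of the groups $P_T$, the subgroup $H$ is Morse and malnormal in $G$.
\end{prop}

\begin{proof}
Call a set of vertices of $Y$ \emph{small} if it has diameter at most $6$ and is disjoint from its translates by non-trivial elements of $H$.

\textbf{Shadows on $K_0$.} Put $\Sigma(x)=\{\pi(x)\}$. Properties (S1) and (S2) are clear. Fix a word in $E$ representing $g\in K_0$. If $\pi(x)\neq\pi(xg)$, then the path from $x$ labelled by this word uses an edge of $Y$. The edges of $Y$ with a given label form one $H$-orbit, so there are finitely many possibilities for $Hx$. This proves (S3).

Let $T$ be admissible and $k\in K_0$. The coset $kM_T$ is the vertex set of a connected subgraph of $X$ with colours in $T$. The map $\pi$ either collapses an edge or fixes it. So $\pi(kM_T)$ is a single vertex, or lies in one component of the preimage of $Z_T$ in $Y$. By Lemma \ref{lem:colours}, such a component maps isomorphically onto a component of $Z_T$. Therefore
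\begin{equation}\label{eq:small}
\Sigma(kM_T)\text{ is small for all $k\in K_0$ and all admissible $T$.}
\end{equation}

\textbf{Shadows on $K$ and $G$.} By \eqref{eq:small} for single colours, Lemma \ref{lem:extension} extends $\Sigma$ to $K$, with small shadows. Let $T$ be a palette and $x\in K$. By Lemma \ref{lem:substar}, the gates of the elements of $xD_T$ lie in one coset of $M_T$ or in one coset of some $M_c$. So $\Sigma(xD_T)$ is small by \eqref{eq:small}. A second application of Lemma \ref{lem:extension} extends $\Sigma$ to $G$, again with small shadows. By Lemma \ref{lem:orbit} and Proposition \ref{prop:criterion}, $H$ is Morse in $G$.

\textbf{Malnormality.} Let $g\in G\setminus H$. We claim that $\Sigma$ is constant on $gH$. If $g\notin K$, then $gH$ lies in one branch of $G$. If $g\in K\setminus K_0$, it lies in one branch of $K$. If $g\in K_0$, it lies in the copy $gY\neq Y$, which $\pi$ collapses. This proves the claim. If now $hg=gh'$ with $h,h'\in H$, then $h\Sigma(g)=\Sigma(gh')=\Sigma(g)$. Since $\Sigma(g)$ is small, $h=1$.
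\end{proof}

Finitely generated subgroups of finitely presented groups are recursively presented. So Lemma \ref{lem:fp} and Proposition \ref{prop:morse} prove Theorem \ref{thm:embedding}, apart from statements (1)--(3).

\section{Asphericity and Dehn functions}\label{sec:refinements}

We keep the notation of the previous section. We prove the rest of Theorem \ref{thm:embedding} by choosing $\mc R$ and the groups $P_T$ suitably.

\subsection{Asphericity}

Recall that a graph of aspherical complexes with $\pi_1$-injective edge maps is aspherical \cite{SW79}.

\begin{proof}[Proof of Theorem \ref{thm:embedding}(1)]
Let $\langle\mc S\mid\mc R\rangle$ be a recursive aspherical presentation. Then $Y$ is contractible, and hence so is $X$. So $\ov Z$ is aspherical. By Lemma \ref{lem:colours}, each $\ov Z_T$ is homotopy equivalent to a graph.

Let $C_K$ be the presentation complex of \eqref{eq:K}. For a palette $T$, let $C_T\subseteq C_K$ be the subcomplex given by the generators with colour in $T$ and the square relators with palette $T$. Up to homotopy, $C_K$ is the graph of spaces obtained by joining $\ov Z$ to the roses of the $F_c$ along the roses on the sets $E_c$. Indeed, the passage from one to the other eliminates each $e\in E$ using the $2$-cell that equates it with its word in $F_c$. In the same way, $C_T$ is obtained from $\ov Z_T$ and the roses of the $F_c$ with $c\in T$. By Lemma \ref{lem:psi}, the complexes $C_K$ and $C_T$ are aspherical and $\pi_1(C_T)=D_T$.

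A square relator is a product of four non-trivial reduced words in four different alphabets, so it is cyclically reduced. The square can be decoded from it. Hence $C_T$ gives a recursive aspherical presentation of $D_T$. By Theorem \ref{thm:blackbox}(ii), we may choose $P_T$ with a finite aspherical presentation complex $B_T$.

Realise $D_T\leq P_T$ by a cellular map $C_T\to B_T$, and attach the mapping cylinders of these maps to $C_K$. The result is aspherical and has fundamental group $G$. Each $2$-cell $q$ of $C_K$ lies in exactly one $C_T$. So it is a free face of the $3$-cell $q\times[0,1]$ of the corresponding cylinder. Collapse all these pairs. What remains consists of the $1$-skeleton of $C_K$, the complexes $B_T$, and the cylinders over the $1$-skeleta of the $C_T$. This is a finite aspherical $2$-complex, and collapsing a maximal tree gives the required presentation.
\end{proof}

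\subsection{The word problem}

In this subsection $\mc R$ is the set of all non-empty cyclically reduced words that are trivial in $H$. The next two lemmas hold for every $H$.

\begin{lem}\label{lem:filling}
A word of length $n$ that is trivial in $K$ is freely equal to a product of polynomially many conjugates of square relators of polynomial length, and their inverses.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:cutting} to the star $K$. Each new letter lies in some $M_c$ and is represented by a subword of the original word, so its image under $\psi$ has length at most $n$. Write it as a word in $E_c$ using Lemma \ref{lem:psi}. The steps inside a group $F_c$ are then free equalities. Each step inside $K_0$, and the final trivial word, gives a loop in $X$ of length $O(n^2)$. Its inner edges belong to grids $Q_r$ with $\abs r\leq n$.

Since $X$ is a tree of copies of $Y$, this loop splits into loops that lie in single copies. Consider one of them. If it misses $Y_0$, we fill it inside its grid. Otherwise we push it into $Y_0$ as in Lemma \ref{lem:orbit}, across polynomially many squares of the grids it visits. After removing backtracking, the resulting loop is trivial or reads a word $r\in\mc R$ of length $O(n^2)$. In the latter case it bounds a copy of $Q_r$.

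In total we have used polynomially many squares, all from grids $Q_r$ with $\abs r=O(n^2)$. A square relator coming from $Q_r$ has length $O(\abs r)$.
\end{proof}

\begin{lem}\label{lem:distortion}
For every palette $T$, the distortion of $D_T$ in $K$ is at most polynomial.
\end{lem}

\begin{proof}
Let $g\in D_T$ have length $n$ in $K$. Consider the geodesic from $K_0$ to $gK_0$ in the Bass--Serre tree of $K$. By Lemma \ref{lem:substar}, its edges are cosets $zM_c$ with $z\in D_T$ and $c\in T$, so they are subsets of $D_T$. A path of length $n$ from $1$ to $g$ in the Cayley graph of $K$ induces a path of length $2n$ in the tree. Therefore it has a vertex in each of these cosets.

These vertices express $g$ as a product of at most $2n+1$ factors, each of length at most $n$ in $K$. Each factor lies in some $F_c$ with $c\in T$, or in $K_0\cap D_T=M_T$. Applying $\psi$ shows that a factor in $F_c$ has length at most $n$ in $F_c$. By Lemma \ref{lem:psi}, a factor in $M_T$ is a product of $O(n)$ edges, each of length $O(n)$ in the generators of $D_T$.
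\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}(2) and (3)]
Call a function \emph{tame} if it is bounded by a computable function in case (2), and by a polynomial in case (3). The word problem of $H$ is accepted non-deterministically in tame time. It suffices to show that $G$ can be chosen with tame Dehn function.

By van Kampen's lemma, the conjugators in Lemma \ref{lem:filling} can be taken of polynomial length. A non-deterministic machine can guess such a product, check the free equality, decode the squares, and verify that the words $r$ involved are trivial in $H$. So the word problem of $K$ is accepted in tame time. We may enlarge the time bound to be superadditive. By Theorem \ref{thm:blackbox}(iii), $K$ is an undistorted subgroup of a finitely presented group $P$ with tame Dehn function.

Let every $P_T$ be a copy of $P$, with $D_T\leq K\leq P$. There is a homomorphism $G\to P$ that is the inclusion on $K$ and the identity on each copy of $P$. Hence $K$ is undistorted in $G$. By Lemma \ref{lem:distortion}, each $D_T$ is at most polynomially distorted in $G$.

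Apply Lemma \ref{lem:cutting} to a trivial word of length $n$ in $G$. Every new letter has polynomial length in the generators of the relevant $D_T$. So the word follows from at most $n+1$ relations of polynomial length, each holding in $K$ or in some $P_T$, together with polynomially many of the relations that identify generators of the $D_T$. A relation in $P_T$ has tame area. By Lemma \ref{lem:filling}, a relation in $K$ follows from polynomially many square relators of polynomial length. Each of these holds in some $P_T$, and so has tame area. Thus the Dehn function of $G$ is tame.
\end{proof}

\subsection{Quadratic Dehn functions}

The group $H_0$ of the next section has word problem in $\mathrm P$ and is not finitely presented. So the following proposition shows that Theorem \ref{thm:embedding}(3) has no quadratic version.

\begin{prop}\label{prop:quadratic}
If $G$ has at most quadratic Dehn function, then every Morse subgroup $H$ of $G$ is finitely presented.
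\end{prop}

\begin{proof}
By \cite[Theorem 1.4]{ACGH17}, nearest point projection to $H$ is sublinearly contracting. In particular, there is a non-decreasing sublinear function $\rho$ such that adjacent vertices within distance $R$ of $H$ have projections at distance at most $\rho(R)$. By \cite{Pap96}, $G$ has a linear isodiametric function.

A loop of length $n$ in the Cayley graph of $H$ therefore bounds a van Kampen diagram over $G$ lying within distance $Cn$ of $H$, for a constant $C$. Project its vertices to $H$, and join the images of adjacent vertices by geodesics of $H$. Since $H$ is undistorted, this subdivides the loop into loops of length $O(\rho(Cn)+1)$. For large $n$ this is less than $n$. By induction, $H$ is presented by its relations of bounded length.
\end{proof}

\section{Examples of groups with non-$\sigma$-compact Morse boundary}\label{sec:examples}

We start from the example in \cite[Section 3.3]{Zbi26},
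\[
H_0=\Bigl\langle x,y\Bigm| r_i=\prod_{j=0}^{2i}xy^{i^2+j},\ i\geq14\Bigr\rangle .
\]
Every exponent of $y$ occurs only once in this list. So a piece of $r_i$ contains at most one letter $x$, and has length less than $2(i+1)^2$, whereas $\abs{r_i}=(2i+1)(i^2+i+1)$. The presentation is therefore $C'(1/6)$, and the ratio of piece length to relator length tends to $0$. By \cite[Section 3.1]{Zbi26}, the Morse boundary of an infinite presentation with these two properties is not $\sigma$-compact.

No relator is a proper power, so the presentation is aspherical \cite{CCH81,LS77}. The relators of length at most $2n$ can be listed in time polynomial in $n$, so Dehn's algorithm solves the word problem in polynomial time. No relator follows from the others, so $H_0$ is not finitely presented.

\begin{proof}[Proof of Theorem \ref{thm:examples}(1) and (2)]
Apply Theorem \ref{thm:embedding}(1), respectively (3), to $H_0$. By Lemma \ref{lem:transitive}(ii), the resulting groups have non-$\sigma$-compact Morse boundary. By \cite[Theorem A]{HSZ24}, they are not Morse local-to-global.
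\end{proof}

\subsection{Aspherical manifolds}

As in \cite{Sap14}, we pass to manifolds by Davis's reflection trick \cite[Section 11.1]{Dav08}. Let $G$ have a finite aspherical presentation. Attaching $1$- and $2$-handles to a $4$-ball according to this presentation gives a compact aspherical $4$-manifold $N$ with fundamental group $G$. Triangulate $\partial N$ as a flag complex, and let $L$ be its preimage in the universal cover of $N$. Then $L$ is locally finite, and $G$ acts on it freely and cocompactly.

Let $W$ be the right-angled Coxeter group generated by the vertices of $L$, with adjacent vertices commuting. The reflection trick says that $\Gamma=W\rtimes G$ has a finite index subgroup that is the fundamental group of a closed aspherical $4$-manifold.

\begin{lem}\label{lem:davis}
The subgroup $G$ is Morse in $\Gamma$.
\end{lem}

\begin{proof}
We construct a shadow map with values in $G$. Choose a $G$-equivariant map $p$ from the vertices of $L$ to $G$. Adjacent vertices have uniformly close images. Let $\st(v)$ consist of $v$ and its neighbours. Call $v$ a \emph{first letter} of $w\in W$ if $vw$ is shorter than $w$. For $w\in W$ and $g\in G$, put $\Sigma(wg)=\{g\}$ if $w=1$. Otherwise let $\Sigma(wg)$ be the union of the sets $p(\st(v))$ over the first letters $v$ of $w$. Property (S1) is clear, and (S2) holds because first letters are pairwise adjacent.

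For (S3), fix $w_0g_0\in\Gamma$ and a word for $w_0$. Each coset $Gx$ contains exactly one $w\in W$. Suppose that $w\notin\{1,w_0^{-1}\}$ and that $w$ and $ww_0g_0$ have disjoint shadows. Choose first letters $v$ of $w$ and $v'$ of $ww_0$. Then $\st(v)\cap\st(v')=\emptyset$, and $v$ is not a first letter of $ww_0$.

So our word has a prefix $w_1$, followed by a letter $s$, such that $v$ is a first letter of exactly one of $ww_1$ and $ww_1s$. By the exchange condition, $vww_1=ww_1s$. Distinct generators of $W$ are not conjugate, so $s=v$. Hence $ww_1$ lies in the centraliser of $v$, which is $\langle\st(v)\rangle$. In the same way, $v'$ occurs in our word, and $ww_2\in\langle\st(v')\rangle$ for some prefix $w_2$.

The subgroups $\langle\st(v)\rangle$ and $\langle\st(v')\rangle$ intersect trivially. So the product $(ww_1)^{-1}(ww_2)=w_1^{-1}w_2$ determines $ww_1$. There are finitely many choices of $v,v',w_1,w_2$, and hence of $w$. Proposition \ref{prop:criterion} now applies.
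\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(3)]
Take $G$ from Theorem \ref{thm:examples}(1). By Lemmas \ref{lem:davis} and \ref{lem:transitive}(ii), $\mb\Gamma$ is not $\sigma$-compact. Finite index subgroups of $\Gamma$ have the same Morse boundary.
\end{proof}

\subsection{A universal group}

\begin{proof}[Proof of Corollary \ref{cor:universal}]
List all finite presentations $H_i=\langle\mc S_i\mid\mc R_i\rangle$ effectively, with disjoint generating sets. Let $V$ be the free product of all the $H_i$ and of a free group with basis $\{z_s\}$, where $s$ ranges over $\bigcup_i\mc S_i$. The sets $\{z_s\}$ and $\{sz_s\}$ freely generate subgroups $A_1$ and $A_2$, which together generate $V$. Embed each $A_j$ effectively in a free group of rank two, and let $U$ be the resulting star with centre $V$. Then $U$ is finitely generated and recursively presented.

Fix $i$ and write $V=H_i*V'$. Let $\pi(x)$ be the first syllable of $x\in V$ if that syllable lies in $H_i$, and $1$ otherwise. Suppose that $\pi(x)\neq\pi(xg)$. Then the normal form of $g$ begins with $x^{-1}\pi(x)$, followed by the $H_i$-syllable $\pi(x)^{-1}\pi(xg)$. For fixed $g$ this leaves finitely many cosets $H_ix$. So $x\mapsto\{\pi(x)\}$ is a shadow map with values in $H_i$.

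No letter $z_s$ cancels in a reduced product of the elements $sz_s$ and their inverses. So the $H_i$-syllables of elements of $A_2$ have length at most $2$, while elements of $A_1$ have no such syllables. Thus cosets of $A_1$ and $A_2$ have shadows of diameter at most $2$. By Lemma \ref{lem:extension} and Proposition \ref{prop:criterion}, $H_i$ is Morse in $U$.

By Theorem \ref{thm:embedding}, $U$ is a Morse subgroup of a finitely presented group $G$, and every finitely generated recursively presented group is a Morse subgroup of some $H_i$. By Lemma \ref{lem:transitive}(i), all of them are Morse in $G$.
\end{proof}

\end{document}
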